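\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Cop}{\mathcal{C}\mathrm{op}}
\newcommand{\VCyc}{\mathcal{VC}\mathrm{yc}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\map}{map}
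\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title[Coefficients for totally disconnected groups]
{Arbitrary coefficients for the Farrell-Jones Conjecture\\ for totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We formulate a Farrell-Jones Conjecture with coefficients for totally disconnected locally compact groups that needs no Haar measure and no hypothesis on the coefficients. For discrete groups it contains the conjecture of Bartels and Reich. Its injectivity and surjectivity parts pull back along all continuous homomorphisms. We prove the conjecture for hyperbolic totally disconnected groups and for groups acting properly, not necessarily cocompactly, on CAT(0)-complexes of bounded geometry. This computes the $K$-theory of smooth representations of these groups over every regular noetherian ring, including mod $p$ and integral representations of reductive $p$-adic groups.
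\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Farrell-Jones Conjecture describes the algebraic $K$-theory of the group ring of a discrete group by means of its virtually cyclic subgroups. Bartels and Reich \cite{BR} admitted as coefficients any additive category with a group action. They proved that injectivity and surjectivity of the assembly map then pull back, separately, along every homomorphism. They also verified their conjecture for fundamental groups of closed negatively curved manifolds.

This paper extends both results to \emph{td-groups}, i.e., totally disconnected locally compact Hausdorff groups, with arbitrary coefficients. The analogs of virtually cyclic subgroups in a td-group $G$ are usually not open, and induction from them does not preserve finite generation. We therefore use groupoids $\calt$ with a smooth $G$-action in place of families of subgroups. Every such $\calt$ and every smooth $G$-category $\cala$ determine an assembly map
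\[
|\bfK_\cala(\calt^{\bullet+1})| \to \bfK_\cala(\pt).
\]
If $\calt$ is a set, this is the usual assembly map for the family generated by its isotropy groups. Conjecture~\ref{con:FJ} asserts that it is an equivalence when $\calt$ is the path groupoid of a universal proper $G$-graph. For the coefficients of \cite{BR} this is precisely the conjecture made there, see Proposition~\ref{prop:discrete}.

The first result concerns inheritance.

\begin{theorem}\label{thm:inherit}
Let $\Phi\colon L\to G$ be any continuous homomorphism of td-groups and let $\calt$ be a smooth $G$-groupoid. If the assembly map for $(G,\calt)$ is injective on homotopy groups for all coefficients, then so is the assembly map for $(L,\Phi^*\calt)$. The same holds for surjectivity.

Each of the two halves of Conjecture~\ref{con:FJ} passes from $G$ to $L$ if $\Phi$ is proper, in particular to closed subgroups. Each half also passes to directed unions of open subgroups.
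\end{theorem}

The second result provides examples. A \emph{CAT(0)-complex of bounded geometry} is a piecewise Euclidean or hyperbolic CAT(0)-complex with finitely many shapes of cells and a bound on the number of cells at a vertex.

\begin{theorem}\label{thm:groups}
Conjecture~\ref{con:FJ} holds for the td-group $G$ in each of the following cases.
\begin{enumerate}[(i)]
\item $G$ acts by cellular isometries and with compact open vertex stabilizers on a CAT(0)-complex of bounded geometry.
\item $G$ is hyperbolic, i.e., compactly generated with a Gromov hyperbolic Cayley-Abels graph.
\item $G$ is a closed subgroup of $\GL_n$ over the finite adeles of a global field.
\end{enumerate}
\end{theorem}

Case (i) includes the reductive groups over non-archimedean local fields. The absence of conditions on the coefficients has the following consequence. Let $R$ be a regular noetherian ring. Let $\cald(G;R)$ be the thick subcategory of the derived category of smooth $G$-representations over $R$ that is generated by the compact inductions $\ind_U^G M$, where $U$ is compact open and $M$ is finitely generated over $R$. If $\IQ\subset R$, this is the category of perfect complexes over the Hecke algebra. Write $\Cop$ for the family of compact open subgroups.

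\begin{corollary}\label{cor:reps}
Let $G$ be as in Theorem~\ref{thm:groups} and let $R$ be a regular noetherian ring. Then compact induction defines an equivalence
\[
\colim_{G/U,\;U\in\Cop}\ \bfK(\cald(U;R)) \xrightarrow{\ \simeq\ } \bfK(\cald(G;R)),
\]
where the homotopy colimit is taken over the orbit category. In particular, $K_n(\cald(G;R))=0$ for $n<0$ and $K_0(\cald(G;R))=\colim K_0(\cald(U;R))$.
\end{corollary}

For example, let $G$ be reductive over a local field of residue characteristic $p$, and let $k$ be a field of characteristic $p$. Then $K_0(\cald(G;k))$ is finitely generated. It is generated by the compact inductions of the finitely many simple representations of the vertex stabilizers in the extended building.

The closest earlier work is by Bartels and L\"uck \cite{BL-padic}. They formulate Farrell-Jones Conjectures for Hecke algebras and prove Corollary~\ref{cor:reps} for closed subgroups of reductive $p$-adic groups, when $R$ contains $\IQ$ and has finite global dimension. Inheritance by closed subgroups, modulo compact normal subgroups, is proved in \cite{BL-inherit}. Completed Kac-Moody groups are treated in \cite{BLW}, and Hecke algebras in prime characteristic in \cite{Lueck}. Hecke algebras require a Haar measure with values in $R$, so these results do not apply to the example above or to $R=\IZ$. We do not compare Conjecture~\ref{con:FJ} with the $\mathcal{C}\mathrm{vcy}$-conjecture of \cite{BL-padic}. For discrete groups acting cocompactly, (i) and (ii) go back to \cite{BLR,Wegner}; see also \cite{KR,BKW}.

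We borrow the transfer to large balls and the geodesic estimates from \cite{BL-flow,Wegner,KR}, and the use of sequences from \cite{BLR,BKW}. The treatment of trees in Section~\ref{sec:reps} follows Waldhausen \cite{Waldhausen}. The new geometric input is a general position statement, Proposition~\ref{prop:position}, which replaces long thin covers and all analysis of periodic geodesics.

We do not prove Conjecture~\ref{con:FJ} for all td-groups. That would include the $K$-theoretic Farrell-Jones Conjecture for all discrete groups.

\medskip
The sections are:

\begin{tabular}{ll}
\ref{sec:intro}. & Introduction\\
\ref{sec:category}. & The category $\cala\ast_G\calx$\\
\ref{sec:conjecture}. & The conjecture with coefficients\\
\ref{sec:inheritance}. & Inheritance properties\\
\ref{sec:reps}. & Smooth representations\\
\ref{sec:control}. & Controlled algebra\\
\ref{sec:applications}. & Applications\\
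\ref{sec:position}. & General position
\end{tabular}

\section{The category $\cala\ast_G\calx$}\label{sec:category}

A $G$-set is \emph{smooth} if its isotropy groups are open, and \emph{proper} if they are compact open. A \emph{smooth $G$-category} is a small dg category over $\IZ$ with a strict $G$-action for which objects and morphisms have open stabilizers. Smooth $G$-groupoids are defined in the same way. Sets are regarded as discrete groupoids, and groupoids as dg categories by linearization. For a set $W$ let $\overline W$ be the groupoid with exactly one morphism between any two elements of $W$. Tensor products are taken over $\IZ$.

\begin{definition}
Let $\cala$ and $\calx$ be smooth $G$-categories. An object of $\cala\ast_G\calx$ is a proper $G$-set $T$ with finitely many orbits, together with an equivariant family $(b_t)_{t\in T}$ of objects of $\cala\otimes\calx$. A morphism $(T,b)\to(T',b')$ is a matrix of morphisms $\phi_{t',t}\colon b_t\to b'_{t'}$ of the same degree, with $g\phi_{t',t}=\phi_{gt',gt}$ and with only finitely many non-zero entries for each $t$. Composition is matrix multiplication and the differential acts entrywise. We put
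\[
\bfK_\cala(\calx)=\bfK\big(\Perf(\cala\ast_G\calx)\big).
\]
\end{definition}

Here $\bfK$ is non-connective $K$-theory and $\Perf$ is the stable $\infty$-category of perfect modules. We tacitly restrict $T$ to a small set of models. Every object is a direct sum of objects $(b,U)$ with $T=G/U$, and
\begin{equation}\label{eq:hom}
\Hom\big((b,U),(b',V)\big)=\Big(\bigoplus_{gV\in G/V}(\cala\otimes\calx)(b,gb')\Big)^U .
\end{equation}

\begin{example}\label{ex:discrete}
Let $G$ be discrete and let $\cala_0$ be an additive category with $G$-action. For $\cala=\cala_0\otimes\overline G$ only free sets $T$ occur. For a $G$-set $S$ the category $\cala\ast_G S$ is then naturally equivalent to the category attached to $\cala_0$ and $S$ in \cite[Definition~2.1]{BR}.
\end{example}

Fix a $G$-set $I$ consisting of countably many copies of $G/H$ for each open subgroup $H$. For $\calx$ concentrated in degree $0$, let $\calx_\oplus$ be the category of families of objects of $\calx$ indexed by finite subsets of $I$, with matrices as morphisms. Let $\Ch(\calx)$ be the dg category of bounded complexes over $\calx_\oplus$. Both are smooth $G$-categories, and a fixed point of $I$ gives an inclusion $\calx\to\calx_\oplus$.

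\begin{lemma}\label{lem:basic}
The functor $\bfK_\cala$ commutes with filtered colimits. It sends the following equivariant functors to equivalences:
\begin{enumerate}[(i)]
\item fully faithful functors $\calx\to\caly$ such that, for each compact open $V$, every $V$-fixed object of $\caly$ is $V$-equivariantly isomorphic to the image of a $V$-fixed object;
\item the inclusions $\calx\to\calx_\oplus\to\Ch(\calx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of a filtered colimit of smooth $V$-sets that is fixed by the compact group $V$ is fixed at some stage, because open subgroups of $V$ have finite index. With \eqref{eq:hom} this gives the first claim. In (i) and (ii) the induced functors are fully faithful, and each object of the target is obtained from the image by isomorphisms, sums and cones.
\end{proof}

We use the following form of the localization theorem.

\begin{lemma}\label{lem:loc}
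Let $F\colon\calc\to\cald$ be an exact functor of small idempotent complete stable $\infty$-categories that vanishes on a thick subcategory $\caln$. Suppose that $\calc$ has a set of generators whose images generate $\cald$. Suppose that each generator $c$ is the initial term of a directed system $(c_i)$ in which the cones of all $c\to c_i$ lie in $\caln$, and for which
\[
\colim_i\map(c',c_i)\to\map(Fc',Fc)
\]
is an equivalence for all generators $c'$. Then $\cald$ is the idempotent completion of $\calc/\caln$, and $\bfK(\caln)\to\bfK(\calc)\to\bfK(\cald)$ is a cofiber sequence.
\end{lemma}

\begin{proof}
The displayed map is an equivalence for all $c'\in\calc$. So the ind-object $(c_i)$ is right orthogonal to $\caln$, and the left hand side is the mapping spectrum in $\calc/\caln$. Hence $\calc/\caln\to\cald$ is fully faithful with dense image. Now use that $\bfK$ is a localizing invariant \cite{BGT}.
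\end{proof}

\section{The conjecture with coefficients}\label{sec:conjecture}

The powers of a smooth $G$-groupoid $\calt$ form a simplicial object $\calt^{\bullet+1}$ with an augmentation to $\pt$. The \emph{assembly map} for $(G,\calt,\cala)$ is the induced map $|\bfK_\cala(\calt^{\bullet+1})|\to\bfK_\cala(\pt)$. If $\calt$ is a $G$-set, then $|\calt^{\bullet+1}|$ is a classifying space for the family generated by its isotropy groups, and we obtain the assembly map of Davis and L\"uck \cite{DL}.

With $\cala$ understood, let $\bfE_\calt(\calx)$ be the cofiber of the assembly map for $(G,\calt,\cala\otimes\calx)$. It is a colimit of spectra of the form $\bfK_{\cala'}(\calx)$. Therefore equivalences and cofiber sequences that hold naturally for all coefficients carry over to $\bfE_\calt$.

\begin{lemma}\label{lem:compare}
Let $\cals$ and $\calt$ be smooth $G$-groupoids.
\begin{enumerate}[(i)]
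\item If there is an equivariant functor $\cals\to\calt$, then $\bfE_\calt(\cals)=0$.
\item If $\bfE_\calt(\cals^k)=0=\bfE_\cals(\calt^k)$ for all $k\ge1$, then the assembly maps for $\cals$ and $\calt$ are equivalent. This applies if there are equivariant functors in both directions.
\item If there is an equivariant functor $\cals\to\calt$ and the assembly map for $\cals$ is an equivalence for all coefficients, then so is the one for $\calt$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the functor gives $\cals\times\calt^{\bullet+1}\to\cals$ an extra degeneracy. In (ii), the realization of $\bfK_\cala(\cals^{\bullet+1}\times\calt^{\bullet+1})$ maps by equivalences to both sources. Part (iii) follows from (i) and (ii).
\end{proof}

For a graph $\Gamma$ let $\Pi(\Gamma)$ be the fundamental groupoid with the vertices as objects. Let $S_G=\coprod_{U\in\Cop}G/U$ and let $\Pi_G$ be the groupoid of the complete graph on $S_G$. If the vertex set of a $G$-graph $\Gamma$ is proper, it admits a $G$-map to $S_G$, and this induces an equivariant functor $\Pi(\Gamma)\to\Pi_G$.

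\begin{conjecture}[Farrell-Jones Conjecture with Coefficients for td-groups]\label{con:FJ}
For every smooth $G$-category $\cala$ the assembly map
\[
|\bfK_\cala(\Pi_G^{\bullet+1})|\to\bfK_\cala(\pt)
\]
is an equivalence.
\end{conjecture}

\begin{proposition}\label{prop:discrete}
In the situation of Example~\ref{ex:discrete}, this map is equivalent to the assembly map $H^G_*(E_{\VCyc}G;\bfK_{\cala_0})\to H_*^G(\pt;\bfK_{\cala_0})$ of \cite{BR}.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:compare}(ii) to $\Pi_G$ and $S=\coprod_{V\in\VCyc}G/V$. Since only free orbits occur, $\bfK_\cala$ inverts all equivariant functors that are equivalences of groupoids. A virtually cyclic group $V$ acts properly on a tree $Y$, namely a point or a line. Then $\Pi(G\times_VY)$ is equivalent to $G/V$ and maps to $\Pi_G$. Hence $\bfE_{\Pi_G}(S^k)=0$.

The transport groupoid $G\ltimes\Pi_G^k$ is connected; let $G_k$ be a vertex group. Then $\bfE_S(\Pi_G^k)$ is the cofiber of the assembly map of \cite{BR} for $G_k$ and the pull-back of the family $\VCyc$ along $G_k\to G$. The group $G_k$ embeds in $(G_1)^k$, and $G_1$ acts with finite stabilizers on the universal cover of the complete graph. So each finitely generated subgroup of $G_k$ lies in a product of finitely generated virtually free groups. Such products satisfy the conjecture of \cite{BR} by \cite{Wegner}. That conjecture passes to subgroups \cite{BR} and directed unions, and implies the corresponding statement for all larger families \cite{BEL}. Hence $\bfE_S(\Pi_G^k)=0$.
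\end{proof}

\section{Inheritance properties}\label{sec:inheritance}

Let $\Phi\colon L\to G$ be a continuous homomorphism. Let $\calc_G$ be the category whose objects are the compact open subsets $C\subset G$ and whose morphisms $C\to C'$ are the locally constant functions $C\cap C'\to\IZ$. Composition is multiplication followed by extension by zero. The group $L\times G$ acts smoothly by $(l,g)C=\Phi(l)Cg^{-1}$. For a smooth $L$-category $\calb$ put
\[
\ind_\Phi\calb=\calb\ast_L\calc_G ,
\]
with $G$ acting through $\calc_G$. This is a smooth $G$-category. For discrete groups the next result corresponds to the induction argument of \cite{BR}.

\begin{proposition}\label{prop:ind}
There is an equivalence $(\ind_\Phi\calb)\ast_G\calt\to\calb\ast_L\Phi^*\calt$ that is natural in the smooth $G$-groupoid $\calt$.
\end{proposition}

\begin{proof}
An object of the source is a family of $L$-sets indexed by a $G$-set, with labels. Their disjoint union is a proper $(L\times G)$-set $T$ with finitely many orbits, equipped with an equivariant family $(b_t,C_t,x_t)$ in $\calb\otimes\calc_G\otimes\calt$. Morphisms are the $(L\times G)$-invariant matrices over this category with finite columns. We view their entries as locally constant functions on $C_t\cap C_{t'}$.

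Let $T_1=\{t\mid 1\in C_t\}$, with $l\in L$ acting as $(l,\Phi(l))$. This is a proper $L$-set. Its orbits correspond to the $(L\times G)$-orbits in $\{(t,c)\mid c\in C_t\}$, of which there are finitely many by compactness. Send the given object to $(b_t,x_t)_{t\in T_1}$, and evaluate the entries of morphisms at $1$. This is a dg functor, natural in $\calt$.

An invariant matrix satisfies
\[
\phi_{t',t}(c)=c^{-1}\cdot\phi_{ct',ct}(1)\qquad\text{for } c\in C_t\cap C_{t'}.
\]
Conversely, this formula extends every $L$-invariant matrix between the sets $T_1$ to an invariant matrix. The entries are locally constant by smoothness, and the columns are finite because $C_t$ is compact. So the functor is fully faithful.

Finally, consider an object $(b\otimes x,U)$ of the target. The compact group $\Phi(U)$ lies in a compact open subgroup $V$ of the stabilizer of $x$. The object $b'=(b\otimes V,U)$ of $\ind_\Phi\calb$ is fixed by $V$, and $(b'\otimes x,V)$ is sent to $(b\otimes x,U)$, up to isomorphism.
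\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inherit}]
Apply Proposition~\ref{prop:ind} to $\calt^{\bullet+1}\to\pt$. It identifies the assembly maps for $(L,\Phi^*\calt,\calb)$ and $(G,\calt,\ind_\Phi\calb)$. This proves the first part.

Every compact subgroup of $G$ lies in a compact open one, so there is an equivariant functor $\Pi_L\to\Phi^*\Pi_G$. If $\Phi$ is proper, then $\Phi^*S_G$ is a proper $L$-set, and there is also one in the opposite direction. Lemma~\ref{lem:compare}(ii) gives the statement about proper homomorphisms.

Let $G$ be the directed union of open subgroups $G_i$. By \eqref{eq:hom} the assembly map for $(G,\Pi_G)$ is the filtered colimit of those for $(G_i,\Pi_G)$. We have just seen that these are equivalent to the ones for $(G_i,\Pi_{G_i})$.
\end{proof}

\section{Smooth representations}\label{sec:reps}

Let $R$ be regular noetherian. We first realize $\cald(G;R)$ by a choice of coefficients.

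Let $A$ be the ring of functions $G\to\IZ$ that are invariant under left translation by some open subgroup. Let $\cale$ be its Amitsur complex, $\cale^i=A^{\otimes(i+1)}$. This is a torsion free dg ring with smooth $G$-action, and evaluation at $1$ shows that $\IZ\to\cale$ is a quasi-isomorphism. For $U$ compact open, a $U$-equivariant retraction $G\to U$ makes $A$ an algebra over the locally constant functions on $U$. So for a smooth $U$-module $N$, the module $N\otimes\cale^i$ is an equivariant sheaf on $U$, hence coinduced and acyclic. It follows that
\begin{equation}\label{eq:derived}
(N\otimes\cale)^U\simeq R\Gamma(U,N)
\end{equation}
for every bounded below complex $N$ of smooth $U$-modules.

Choose a smooth representation of $G$ over $R$ containing copies of all the generators $\ind_U^GM$ of $\cald(G;R)$. Its finitely generated projective $R$-submodules, with all $R$-linear maps, form a smooth $G$-category. In this section $\cala$ is the tensor product of that category with $\cale$.

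\begin{lemma}\label{lem:reps}
For $H\subset G$ open, $\Perf(\cala\ast_GG/H)\simeq\cald(H;R)$. If $H$ is compact, this category has a bounded $t$-structure with noetherian heart.
\end{lemma}

\begin{proof}
The category $\cala\ast_GG/H$ is generated by the objects $(M,U)$ over the base point, with $U\subset H$. Send $(M,U)$ to $\ind_U^HM\otimes\cale\simeq\ind_U^HM$. Since $M$ is projective over $R$, we have $\RHom_H(\ind_U^HM,N)=R\Gamma(U,\Hom_R(M,N))$. So the functor is fully faithful by \eqref{eq:hom} and \eqref{eq:derived}.

A smooth $U$-representation that is finitely generated over $R$ factors through a finite quotient of $U$. By regularity it has a finite resolution by such representations that are projective over $R$. Thus the image generates $\cald(H;R)$. If $H$ is compact, $\cald(H;R)$ consists of the bounded complexes whose cohomology is finitely generated over $R$.
\end{proof}

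We need the d\'evissage theorem of Burklund and Levy \cite[Theorem~1.3 and Section~3]{BuL}. Let $F\colon\calc\to\cald$ be an exact functor of small idempotent complete stable $\infty$-categories whose image generates $\cald$. Assume that $\calc$ has a bounded $t$-structure with noetherian heart and that $F$ induces equivalences on the mapping spaces between objects of the heart. Then $\bfK(F)$ is an equivalence. Moreover, $\bfK(\calc)$ is connective \cite{AGH}.

\begin{lemma}\label{lem:devissage}
Let $\calw$ be a smooth $G$-category whose set of objects $\Omega$ is proper. Assume that its morphism complexes are bounded complexes of free abelian groups in degrees $\ge0$, with free cohomology, and that $H^0\calw=\Omega$. Then $\bfK_\cala(\Omega)\to\bfK_\cala(\calw)$ is an equivalence.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reps}, $\calc=\Perf(\cala\ast_G\Omega)$ is a full subcategory of the derived category of smooth equivariant families $(Y_\omega)_{\omega\in\Omega}$, with a bounded $t$-structure and noetherian heart. The image of $F\colon\calc\to\Perf(\cala\ast_G\calw)$ generates. Put $(BY)_\omega=\bigoplus_{\omega'}Y_{\omega'}\otimes\calw(\omega,\omega')$. Then $\map(FY',FY)\simeq\RHom(Y',BY)$: this holds naturally on generators by \eqref{eq:hom} and \eqref{eq:derived}, and both sides are exact in each variable. For $Y$ in the heart, the cone of $Y\to BY$ has cohomology only in degrees $\ge1$. So $F$ is fully faithful on the heart.
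\end{proof}

\begin{proposition}\label{prop:reduction}
For every td-group $G$, the assembly maps for $(G,S_G,\cala)$ and $(G,\Pi_G,\cala)$ are equivalent.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compare} we may replace $\Pi_G$ by $\Pi=\Pi(\Gamma)$, where $\Gamma$ is the barycentric subdivision of the complete graph on $S_G$. Since $S_G$ maps to $\Pi$, it remains to show $\bfE_{S_G}(\Pi^k)=0$ for $k\geq 1$.

Let $\calp$ be the linear category whose objects are the vertices $v$ and edges $e$ of the complete graph, with a generating morphism $e\to v$ whenever $v\in e$. There is an evident functor $\calp\to\Pi$. Let $\caln\subset\Ch(\calp)$ be the full subcategory on the cones $y_{e,v}$ of the generating morphisms. The morphism complex from $y_{e,v}$ to $y_{e',v'}$ is
\[
\calp(e,e')\oplus\calp(v,v')\to\calp(e,v')
\]
in degrees $0$ and $1$. Its cohomology is $\IZ$ in degree $0$ if $(e,v)=(e',v')$. It is $\IZ$ in degree $1$ if $e\ne e'$, $v\ne v'$ and $v'\in e$. Otherwise it vanishes.

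Let $\calw$ be any tensor product of copies of $\caln$, $\calp$, $\Pi$ and smooth $G$-sets. We claim that
\begin{equation}\label{eq:tree}
\bfK_\cala(\calw\otimes\caln)\to\bfK_\cala(\calw\otimes\calp)\to\bfK_\cala(\calw\otimes\Pi)
\end{equation}
is a cofiber sequence. We apply Lemma~\ref{lem:loc} to a generator $(b\otimes x,V)$ with $x\in\calp$. The group $V$ acts with finite orbits on the universal cover of $\Gamma$ based at $x$. For a finite $V$-invariant subtree $Y$ containing the base point, let $x_Y$ be the two-term complex that computes the homotopy colimit of the diagram $Y\to\calp$. It has one summand for each vertex of $Y$, and one summand $e$ for each edge of $Y$ lying over a morphism $e\to v$.

Adding an orbit of leaves to $Y$ changes $x_Y$ by an orbit of cones $y_{e,v}$ or of cones of identities. For $p\in\calp$, the complex $\colim_Y\calp(p,x_Y)$ is the chain complex of a forest with one component for each lift of $p$. So it is quasi-isomorphic to $\Pi(p,x)$. By \eqref{eq:hom} and \eqref{eq:derived} the system $(b\otimes x_Y,V)$ satisfies the hypothesis of Lemma~\ref{lem:loc}. This proves \eqref{eq:tree}.

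There are no morphisms from vertices to edges in $\calp$. By additivity, $\bfK_\cala(\calw\otimes\calp)$ is unchanged if $\calp$ is replaced by its set of objects. Applying this and \eqref{eq:tree} to each factor of $\Pi^k$, we are reduced to showing $\bfE_{S_G}(\calw)=0$, where $\calw$ is a non-empty tensor product of copies of $\caln$ and of proper $G$-sets. Let $\Omega$ be its set of objects. Lemma~\ref{lem:devissage}, applied to $\calw\otimes S_G^j$ for $j\ge0$, gives $\bfE_{S_G}(\calw)\simeq\bfE_{S_G}(\Omega)$. This vanishes because $\Omega$ maps to $S_G$.
\end{proof}

Corollary~\ref{cor:reps} follows from Theorem~\ref{thm:groups}, Proposition~\ref{prop:reduction} and Lemma~\ref{lem:reps}. For its last sentence use that the spectra $\bfK(\cald(U;R))$ are connective.

\section{Controlled algebra}\label{sec:control}

\begin{definition}\label{def:X}
A \emph{bicombed $G$-complex} is a connected simplicial complex $X$ of bounded degree with the following structure.
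\begin{enumerate}[(i)]
\item A metric $d$, bi-Lipschitz equivalent to the path metric in which all simplices are regular with unit edges.
\item Constant speed geodesics $\sigma_{p,q}\colon[0,1]\to X$ from $p$ to $q$, for all $p,q\in X$. This collection is closed under reversal and under passage to subsegments, and
\[
d(\sigma_{p,q}(s),\sigma_{p',q'}(s))\le(1-s)\,d(p,p')+s\,d(q,q').
\]
\item A simplicial $G$-action preserving $d$ and $\sigma$, with open vertex stabilizers, such that distinct vertices of a simplex lie in distinct orbits.
\end{enumerate}
\end{definition}

The condition on orbits can be arranged by barycentric subdivision. Closed balls in $X$ are compact. By a \emph{segment} we mean the image of some $\sigma_{p,q}$, and a set is \emph{convex} if it contains the segment between any two of its points. Non-empty convex sets are contractible. Segments, balls, fixed point sets, and metric neighborhoods of convex sets are convex. We write $N_r$ for the closed $r$-neighborhood.

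Fix such an $X$ and put $N=2\dim X$. The following is proved in Section~\ref{sec:position}.

\begin{proposition}\label{prop:position}
For each $n\ge1$ there are $\e_n\in(0,1]$ and closed $G$-invariant sets $\Sigma_{n,0},\dots,\Sigma_{n,N}\subset X$ with the following properties.
\begin{enumerate}[(i)]
\item Each fundamental groupoid $\Pi_1(X\setminus\Sigma_{n,m})$ admits an equivariant functor to $\Pi(X^{(1)})$.
\item Each segment of length at most $2n$ has distance at least $n\e_n$ from one of the $\Sigma_{n,m}$.
\end{enumerate}
\end{proposition}

Put $T_n=n+n/\e_n$. For a vertex $x$ and $z\in X$ let $c_{x,z}\colon[0,\infty)\to X$ run along $\sigma_{x,z}$ at unit speed and then stay at $z$. The inequality in Definition~\ref{def:X} and a reparametrization, which costs at most $|d(x,z)-d(x,z')|$, give
\begin{equation}\label{eq:lip}
d(c_{x,z}(u),c_{x,z'}(u))\le2\,d(z,z').
\end{equation}
Let $W_n$ be the smooth $G$-set of all paths
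\[
\omega_{x,z}\colon[-n,n]\to X,\qquad u\mapsto c_{x,z}(T_n+u).
\]
For $0\le b\le n$ write $\omega[b]$ for the segment $\omega([-b,b])$. Call $\omega,\omega'\in W_n$ \emph{$a$-close} if for all $0\le b\le n-a$
\[
\omega'[b]\subset N_{a\e_n}(\omega[b+a])\quad\text{and}\quad\omega[b]\subset N_{a\e_n}(\omega'[b+a]).
\]
If $\omega,\omega'$ are $a$-close and $\omega',\omega''$ are $a'$-close, then $\omega,\omega''$ are $(a+a')$-close.

For smooth $G$-categories $\calx_n$ in degree $0$, let $\prod\calx_n$ consist of those sequences of objects and of morphisms that are fixed by a common open subgroup. Let $\prod'\calx_n=\colim_j\prod_{n\ge j}\calx_n$ be the category of germs. We use the same notation $\prod'$ for spectra.

\begin{definition}
The category $\calo\subset\prod'(\overline{W_n})_\oplus$ has all objects. Thus an object is a germ of finite sets $M_n\subset I$ whose elements are located at paths in $W_n$. A morphism is a germ of integer matrices. It belongs to $\calo$ if there is $a$ such that, for almost all $n$, non-zero entries occur only between $a$-close locations.
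\end{definition}

Now fix a smooth $G$-category $\cala$ and put $\bfE=\bfE_{\Pi(X^{(1)})}$. Forgetting locations defines a map
\[
\lambda\colon\bfE(\calo)\to\bfE\big(\textstyle\prod'\pt_\oplus\big)\to\prod'\bfE(\pt),
\]
where we used Lemma~\ref{lem:basic}.

\begin{proposition}\label{prop:null}
The map $\lambda$ is null-homotopic.
\end{proposition}

\begin{proof}
Call a $G$-invariant function $f\colon\coprod W_n\to[0,\infty)$ \emph{Lipschitz} if its values on $a$-close paths differ by at most $a$. Let $\calo(f)\subset\calo$ be the full subcategory of objects on whose locations $f$ is bounded, uniformly in $n$.

\emph{Mayer-Vietoris.} Suppose $h\le f$ are Lipschitz. For $M\in\calo(h)$ let $M_i$ be the direct summand located where $f\ge i$. The projections $M\to M_i$ have kernels in $\calo(f)$ and are invariant under the stabilizer of $M$. The group $\colim_i\calo(M',M_i)$ is the quotient of $\calo(M',M)$ by the morphisms that factor through $\calo(f)$. So \eqref{eq:hom} and Lemma~\ref{lem:loc} give a cofiber sequence
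\[
\bfE(\calo(f))\to\bfE(\calo(h))\to\bfE(\calo(h)/\calo(f)).
\]
For any Lipschitz $f$ and $f'$ the functor
\[
\calo(f)/\calo(\max(f,f'))\to\calo(\min(f,f'))/\calo(f')
\]
is fully faithful. Each object of its target is invariantly isomorphic to its summand located where $f\le f'$. By Lemma~\ref{lem:basic}(i), $\bfE(\calo(\min(f,f')))$ is therefore the pushout of $\bfE(\calo(f))$ and $\bfE(\calo(f'))$ over $\bfE(\calo(\max(f,f')))$. Since $\max$ distributes over $\min$, induction gives
\begin{equation}\label{eq:MV}
\colim_{\emptyset\ne J\subset\{0,\dots,N\}}\bfE(\calo_J)\simeq\bfE\big(\calo(\min_mf_m)\big),\qquad\calo_J=\calo(\max_{m\in J}f_m),
\end{equation}
for all Lipschitz functions $f_0,\dots,f_N$.

We take for $f_m(\omega)$ the least $j\in[0,n]$ with
\[
d(\omega[n-j],\Sigma_{n,m})\ge(n-j)\e_n .
\]
This function is Lipschitz by the definition of closeness. Proposition~\ref{prop:position}(ii) says that $\min_mf_m=0$. So the right hand side of \eqref{eq:MV} is $\bfE(\calo)$.

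\emph{The pieces.} For $J\neq\emptyset$ let $X_{n,J}$ be the complement of $\bigcup_{m\in J}\Sigma_{n,m}$ and put $\calt_{n,J}=\Pi_1(X_{n,J})$. We define equivariant functors $\calo_J\to\prod'(\calt_{n,J})_\oplus$. A location $\omega$ is replaced by the point $\omega(0)$. A matrix entry from $\omega$ to $\omega'$ is multiplied by the class of the path $\sigma_{\omega(0),\omega'(0)}$.

To see that this is a functor, fix $a$ and take $n>4a$. If $f_m(\omega)\le n/2$ for all $m\in J$, then the open $(n\e_n/2)$-neighborhood of $\omega[n/2]$ lies in $X_{n,J}$. It is convex and contains $\omega'(0)$ for all $\omega'$ that are $2a$-close to $\omega$. So all paths used lie in $X_{n,J}$, and the triangles arising from compositions are null-homotopic there.

These functors are compatible with the inclusions among the $\calo_J$ and with forgetting locations. By \eqref{eq:MV}, $\lambda$ factors through $\colim_J\prod'\bfE(\calt_{n,J})$. Every $\bfE(\calt_{n,J})$ vanishes by Proposition~\ref{prop:position}(i) and Lemma~\ref{lem:compare}(i).
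\end{proof}

\section{Applications}\label{sec:applications}

The next theorem assumes neither properness nor cocompactness.

\begin{theorem}\label{thm:main}
Let $X$ be a bicombed $G$-complex. For every smooth $G$-category $\cala$, the assembly map for $(G,\Pi(X^{(1)}),\cala)$ is an equivalence.
\end{theorem}

We begin with a classical fixed point argument.

\begin{lemma}\label{lem:fixed}
A subgroup $H\subset G$ that preserves a non-empty compact convex set $B\subset X$ fixes a point of $B$.
\end{lemma}

\begin{proof}
By Zorn's Lemma we may assume that $B$ is minimal. Suppose its diameter $\delta$ is positive. Choose a maximal subset $\{p_1,\dots,p_r\}$ with all mutual distances $\delta$. Taking iterated midpoints we find $q\in B$ and positive weights $s_i$ with sum $1$ such that $d(z,q)\le\sum s_i\,d(z,p_i)$ for all $z$. By maximality this is less than $\delta$ for all $z\in B$, hence at most some $\delta'<\delta$. The points of $B$ that are within $\delta'$ of every point of $B$ form a smaller non-empty invariant compact convex set. This is a contradiction.
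\end{proof}

In particular, every compact subgroup fixes a point of $X$, and hence a vertex.

Let $Z(k)\subset X$ be the $G$-set of points whose barycentric coordinates lie in $\frac1k\IZ$. By Definition~\ref{def:X}(i) and the degree bound, there are constants $c$ and $D$, independent of $k$, such that the open balls of radius $c/k$ around the points of $Z(k)$ cover $X$ with multiplicity at most $D+1$.

For given $n$ choose $k$ with $2c/k\le\e_n$. For a finite non-empty set $s\subset Z(k)$ let $Q(s)$ be the intersection of the corresponding balls. For $B\subset X$ let $P_n(B)$ be the poset of all $s$ with $Q(s)\cap B\ne\emptyset$. Let $C_n(B)$ be the chain complex of its order complex. It has length at most $D$ and is finite if $B$ is bounded.

\begin{lemma}\label{lem:nerve}
If $B$ is non-empty, compact, convex and $H$-invariant, then $P_n(B)^H$ is contractible.
\end{lemma}

\begin{proof}
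Let $s$ be $H$-invariant. If $Q(s)$ meets $B$, then so does an intersection of slightly smaller closed balls, and Lemma~\ref{lem:fixed} shows that $Q(s)$ meets $B^H$. Thus $P_n(B)^H$ is the face poset of the nerve of the cover of $B^H$ by the convex open sets $Q(o)\cap B^H$, where $o$ runs through the finite $H$-orbits in $Z(k)$. The set $B^H$ is non-empty and convex. Apply the nerve theorem.
\end{proof}

For a basis element $\beta=(s_0\subset\dots\subset s_j)$ of $C_n(X)$ put $Q(\beta)=Q(s_j)$. By the same argument we can choose points $z(\beta)\in Q(\beta)$ equivariantly. If $\beta'$ is a face of $\beta$, then $Q(\beta)\subset Q(\beta')$, so $d(z(\beta),z(\beta'))\le\e_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We will construct a map $\tau\colon\bfE(\pt)\to\bfE(\calo)$ such that $\lambda\tau$ is the diagonal $\bfE(\pt)\to\prod'\bfE(\pt)$. The diagonal is injective on homotopy groups, so Proposition~\ref{prop:null} then gives $\bfE(\pt)=0$.

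\emph{Step 1: a localization.} Let $P$ be the linearization of the $G$-poset of pairs $(x,t)$ with $x$ a vertex and $t\in\IN$, where $(x,t)\le(x',t')$ if $d(x,x')\le t'-t$. Consider $\cala\ast_GP\to\cala\ast_G\pt$. All objects $(b,V)$ are in the image, because $V$ fixes a vertex. By \eqref{eq:hom}, the systems $(b\otimes(x,t+i),V)$, $i\geq 0$, satisfy the hypothesis of Lemma~\ref{lem:loc}. So $\Perf(\cala\ast_G\pt)$ is the localization of $\Perf(\cala\ast_GP)$ at the morphisms induced by $(x,t)\le(x,t+1)$, up to idempotent completion and naturally in $\cala$.

\emph{Step 2: the transfer.} Let $B_n(x,t)$ be the closed ball of radius $T_n+n+t$ around $x$. Define $\tr\colon P\to\Ch(\calo)$ by
\[
\tr(x,t)=\big(C_n(B_n(x,t))\big)_n ,
\]
with the basis element $\beta$ located at $\omega_{x,z(\beta)}$. Formally, we index it by the pair $(x,\beta)$ and embed the $G$-set of such pairs in $I$. The differential is a morphism in $\calo$ by \eqref{eq:lip}. A relation $(x,t)\le(x',t')$ is sent to the map induced by the inclusions of balls.

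We check that this map is controlled. Put $z=z(\beta)$, $\alpha=d(x,x')$, $\ell=d(x,z)$ and $\ell'=d(x',z)$. Assume $n>t+\alpha$. For $|u|\le n$ put $v=\ell-T_n-u$. Since $\ell\le T_n+n+t+1$, we have $v\le3n$. We compare the points
\[
c_{x,z}(T_n+u)=c_{x,z}(\ell-v)\quad\text{and}\quad c_{x',z}(T_n+u+\ell'-\ell)=c_{x',z}(\ell'-v).
\]
If $v\le0$, both equal $z$. Otherwise $\ell>T_n-n=n/\e_n$, and each of them is within $\alpha v/\ell\le3\alpha\e_n$ of $\sigma_{x',z}(1-v/\ell)$. As $|\ell'-\ell|\le\alpha$, the paths $\omega_{x,z}$ and $\omega_{x',z}$ are $6\alpha$-close. Thus $\tr$ is an equivariant functor.

\emph{Step 3: homotopy inverses.} We show that $\tr(x,t)\to\tr(x,t+1)$ is a $G_x$-equivariant homotopy equivalence over $\calo$. Put $B=B_n(x,t)$ and $B'=B_n(x,t+1)$. For $z\in X$ consider the segment
\[
Y(z)=\{c_{x,z}(u)\mid u\ge T_n+n\}.
\]
It contains $z$ and meets $B$, and $\omega_{x,y}=\omega_{x,z}$ for all $y\in Y(z)$. For a basis element $\beta$ of degree $j$ put
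\[
A(\beta)=N_{(2j+1)\e_n}\big(Y(z(\beta))\big).
\]
This set is compact and convex, contains $Q(\beta)$, meets $B$, and depends $G_x$-equivariantly on $\beta$. By \eqref{eq:lip} it contains $A(\beta')$ for each face $\beta'$ of $\beta$.

Let $H_\beta$ be the stabilizer of $\beta$ in $G_x$; it also fixes the faces of $\beta$. By Lemma~\ref{lem:nerve},
\[
\beta\mapsto P_n(B\cap A(\beta))^{H_\beta}\quad\text{and}\quad\beta\mapsto P_n(B'\cap A(\beta))^{H_\beta}
\]
are acyclic carriers. The first carries the identity of $C_n(B)$ and the second that of $C_n(B')$. Apply the method of acyclic carriers to one basis element in each orbit and extend equivariantly. This produces a $G_x$-equivariant chain map $C_n(B')\to C_n(B)$ and equivariant homotopies from both composites to the identities. All three send $\beta$ into $C_n(A(\beta))$.

If $\beta''$ is a basis element of $C_n(A(\beta))$, then $z(\beta'')$ is within $(2D+2)\e_n$ of $Y(z(\beta))$. By \eqref{eq:lip} the locations of $\beta$ and $\beta''$ are $(4D+4)$-close. So the three maps are morphisms over $\calo$.

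\emph{Step 4: conclusion.} By Steps 1 and 3 and Lemma~\ref{lem:basic}, $\tr$ induces a functor $\Perf(\cala\ast_G\pt)\to\Perf(\cala\ast_G\calo)$, naturally in $\cala$. This defines $\tau$.

After forgetting locations, the constructions of Steps 2 and 3 make sense for every $n$. Hence $\lambda\tau$ lifts to $\prod_n\bfE(\pt)$, and its $n$-th component is induced by the functor $(x,t)\mapsto C_n(B_n(x,t))$. The augmentation is an equivariant natural transformation from this functor to the constant functor $\IZ$. At $(x,t)$ it is a $G_x$-equivariant homotopy equivalence, by Lemma~\ref{lem:nerve} and acyclic carriers. So every component is homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
If $X$ is a bicombed $G$-complex with compact vertex stabilizers, then $\Pi(X^{(1)})$ maps to $\Pi_G$. In this case Conjecture~\ref{con:FJ} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:compare}(iii).

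(i) Take the barycentric subdivision with its CAT(0)-geodesics.

(ii) Let $X$ be the injective hull of the vertex set of a Cayley-Abels graph. By Lang \cite[Theorem~1.1, Proposition~1.3]{Lang}, it is a proper, locally finite polyhedral complex, with cells isometric to polytopes in finite-dimensional $\ell^\infty$-spaces, and it lies within bounded distance of the graph. So $G$ acts cocompactly, and $X$ is finite-dimensional and satisfies Definition~\ref{def:X}(i) after subdivision.

Descombes and Lang \cite[Theorems~1.1 and~1.2]{DeL} show that a proper injective space of finite combinatorial dimension has a unique convex geodesic bicombing, and that it is consistent and reversible. This gives Definition~\ref{def:X}(ii), invariantly under all isometries.

The points of $X$ are functions on the vertices of the graph, and $G$ acts affinely on cells. The finitely many vertices of $X$ in a ball are distinguished by finitely many of their values, so their stabilizers are open. They are compact because the graph is proper and $X$ is within bounded distance of it.

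(iii) The adelic group is the directed union of the open subgroups in which the components outside a given finite set of places are integral. Each of these acts as in (i) on a finite product of extended Bruhat-Tits buildings. Now apply Theorem~\ref{thm:inherit}.
\end{proof}

\section{General position}\label{sec:position}

It remains to prove Proposition~\ref{prop:position}. The sets $\Sigma_{n,m}$ will be randomly perturbed dual skeleta of codimension two. Meeting one of them is one condition on a segment, and segments depend on only $N=2\dim X$ parameters. The Lov\'asz Local Lemma \cite{EL} makes this count uniform over $X$.

\begin{proof}[Proof of Proposition~\ref{prop:position}]
Put $r=\dim X$. The barycentric coordinates $p\mapsto p_v$ have a common Lipschitz constant $\kappa$. Let $w$ be a $G$-invariant function from the vertices to $[1,2]$. Let $a_1(p)\ge a_2(p)\ge a_3(p)$ be the three largest of the numbers $w(v)p_v$, adding zeros if necessary. Put
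\[
\gap_w=a_1-a_3,\qquad\Sigma_w=\{p\mid\gap_w(p)=0\}.
\]
The function $\gap_w$ is $G$-invariant and $4\kappa$-Lipschitz.

For $p\notin\Sigma_w$, one or two of the numbers $\max(0,w(v)p_v-a_3(p))$ are non-zero. Normalizing them gives an equivariant map $X\setminus\Sigma_w\to X^{(1)}$. Orient the edges invariantly and move each interior point of an edge to the initial vertex. This defines an equivariant functor $\Pi_1(X^{(1)})\to\Pi(X^{(1)})$. So every $\Sigma_w$ has property (i).

Choose $w_0,\dots,w_N$ at random, with independent uniformly distributed values for all indices and all orbits of vertices. Fix $p\in X$ and $\eta\le1/(2r+2)$. We always have $a_1(p)\ge1/(r+1)$. So if $\gap_{w_m}(p)<\eta$, there are three vertices of the simplex carrying $p$ with $p_v>1/(4r+4)$ whose weighted coordinates differ by less than $\eta$. They lie in distinct orbits. Given the first weight, each of the other two is confined to an interval of length $2\eta(4r+4)$. Hence
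\begin{equation}\label{eq:prob}
\operatorname{Prob}\big(\gap_{w_m}(p)<\eta\big)=O(\eta^2),
\end{equation}
uniformly in $p$.

Fix $n$. Let $k$ be large, let $c$ and $Z(k)$ be as in Section~\ref{sec:applications}, and put $\eta=8\kappa(c+3)/k$. The implied constants below depend only on $X$ and $n$. For $p,q\in Z(k)$ with $d(p,q)\le3n$, consider the sample points $\sigma_{p,q}(j/kn)$, $0\le j\le kn$. Call $(p,q)$ \emph{bad} if for every $m$ there is a sample point with $\gap_{w_m}<\eta$. By \eqref{eq:prob} and independence this has probability $O(k^{-N-1})$.

For a simplex $\Delta$, let $A_\Delta$ be the event that there is a bad pair with $p\in\Delta$. There are $O(k^{2r})$ pairs to consider, so $A_\Delta$ has probability $O(1/k)$. This event depends only on the orbit of $\Delta$, and only on the weights of vertices within a distance of $\Delta$ that is bounded independently of $k$. Since $X$ has bounded degree, it shares variables with the events of only a bounded number $b$ of other orbits.

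For large $k$ all these probabilities are at most $1/(e(b+1))$. The Local Lemma then shows that any finite set of the events can be avoided. The events are open subsets of the compact space of weights, so there is a choice of $w_0,\dots,w_N$ avoiding all of them.

Now let $d(p,q)\le2n$. Choose $p',q'\in Z(k)$ within $c/k$ of $p$ and $q$; for large $k$ we have $d(p',q')\le3n$. Every point of $\sigma_{p,q}$ is within $(c+3)/k$ of a sample point of $(p',q')$. This pair is not bad, so for some $m$ we have $\gap_{w_m}\ge\eta/2$ along $\sigma_{p,q}$. Thus the segment has distance at least $\eta/(8\kappa)$ from $\Sigma_{w_m}$. Property (ii) holds with $\Sigma_{n,m}=\Sigma_{w_m}$ and $\e_n=\min(1,\eta/(8\kappa n))$.
\end{proof}

\end{document}
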